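\documentclass[a4paper,11pt]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\F}{\mathbb F}
\newcommand{\bG}{\mathbf G}
\newcommand{\bS}{\mathbf S}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\fg}{\mathfrak g}
\newcommand{\laurent}[2]{#1(\!(#2)\!)}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\PGl}{PGL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem*{MainTheorem}{Theorem \ref{th:main}}
\newtheorem*{ProductTheorem}{Theorem \ref{th:products}}
\newtheorem*{DimCorollary}{Corollary \ref{cor:dim3}}
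\newtheorem*{PlaneCorollary}{Corollary \ref{cor:a2}}
\newtheorem*{QICorollary}{Corollary \ref{cor:qi}}
\newtheorem*{NoCorollary}{Corollary \ref{cor:none}}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Construction}[Theorem]{Construction}
\newtheorem*{Remark}{Remark}

\title{Lattices in Bruhat--Tits Buildings are Arithmetic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We prove that every lattice in the full automorphism group of an irreducible Bruhat--Tits building of dimension at least two is arithmetic. In positive characteristic this does not follow from the theorem of Margulis and Venkataramana, because automorphisms of the local field act on the building as well. We show that a lattice, uniform or not, involves only finitely many field automorphisms. This confirms a suggestion of Essert and answers the question of Bader, Caprace and L\'ecureux whether \emph{Galois lattices} exist in higher rank.

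It follows that all lattices in locally finite, thick, irreducible affine buildings of dimension at least three are arithmetic. We also determine the finitely generated groups which are quasi-isometric to a higher rank Bruhat--Tits building. In positive characteristic there are none, unless the algebraic group is of type $A$.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

There are two ways to obtain a lattice in an affine building. The first one is number theory. A simple algebraic group $G$ over a local field acts on its Bruhat--Tits building $X$, and arithmetic subgroups of $G$ are lattices. The second one is geometry. One writes down a finite complex of groups whose local developments are spherical buildings and passes to the universal cover. The fundamental group is then a lattice in the full automorphism group of some building, and no algebraic group is visible in the construction.

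Two classical theorems come close to saying that the second method gives nothing new in high dimensions. By the classification of Tits \cite{Tit86,Wei09}, a locally finite, thick, irreducible affine building of dimension at least three is a Bruhat--Tits building. By the theorem of Margulis and Venkataramana \cite{Mar91,Ven88}, every lattice in $G$ is arithmetic if $X$ has dimension at least two.

These theorems do not quite fit together, since geometry produces lattices in $\Aut(X)$ and not in $G$. In characteristic zero, $G$ has finite index in $\Aut(X)$ and the difference is harmless. But if $G=\PGl_n(k)$ with $k=\laurent{\F_q}{t}$, for instance, then $\Aut(X)$ contains the group
\[
  \PGl_n(k)\rtimes\Aut(k).
\]
The compact group $\Aut(k)$ contains all substitutions $t\mapsto t+a_2t^2+a_3t^3+\cdots$. These form the Nottingham group, which is so large that every countably based pro-$p$ group embeds into it, where $p$ is the characteristic \cite{Cam97}. A lattice with infinite image in $\Aut(k)$ would be a non-arithmetic lattice in a classical building.

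Essert met this difficulty in his thesis, where he constructs panel-regular lattices in two-dimensional affine buildings. He suggests in \cite[Section 1.3]{Ess10} that those acting on classical buildings might be virtually contained in the algebraic group, and he expects in \cite[Chapter 11]{Ess10} that higher-dimensional constructions would only produce arithmetic groups. Bader, Caprace and L\'ecureux call a lattice with infinite image in $\Aut(k)$ a \emph{Galois lattice}. They show that Galois lattices exist in rank one, and they state their existence in higher rank as an open question \cite[Section 1.1]{BCL19}. In this paper we prove that there are none.

\minisec{The structure of this paper}
Section \ref{sec:results} contains the results and an outline of the method. Section \ref{sec:buildings} collects the known facts we use. In Section \ref{sec:semilinear}, we study semilinear maps over local fields; buildings play no role there. These results are applied to uniform lattices in Section \ref{sec:uniform} and to non-uniform lattices in Section \ref{sec:nonuniform}. Section \ref{sec:normal} deals with normal subgroups. The main results are deduced in Section \ref{sec:arithmeticity}, and Section \ref{sec:problems} lists open problems.

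\section{Main results}\label{sec:results}

Throughout this paper, $k$ is a non-archimedean local field and $\bG$ is a connected, adjoint, absolutely simple $k$-group of $k$-rank at least two. We write $G=\bG(k)$ and denote the Bruhat--Tits building by $X$. Every irreducible Bruhat--Tits building of dimension at least two arises in this way.

\begin{MainTheorem}[Arithmeticity]
  Let $\Gamma$ be any lattice in $\Aut(X)$. Then $\Gamma\cap G$ has finite index in $\Gamma$, and $\Gamma$ is arithmetic.
\end{MainTheorem}

\noindent There is no restriction on the characteristic, on the residue field or on the type of $\bG$, and the lattice need not be uniform. We obtain a statement whose hypotheses are purely geometric.

\begin{DimCorollary}
  Every lattice in the automorphism group of a locally finite, thick, irreducible affine building of dimension at least three is arithmetic.
\end{DimCorollary}

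\noindent In dimension two there are exotic buildings. For type $\tilde A_2$, and in particular for the panel-regular lattices of this type in \cite{Ess10}, the building alone decides the nature of the lattice.

\begin{PlaneCorollary}
  For a uniform lattice $\Gamma$ in a locally finite, thick building of type $\tilde A_2$, the following are equivalent: the building is a Bruhat--Tits building; $\Gamma$ is arithmetic; $\Gamma$ is linear over a field.
\end{PlaneCorollary}

\noindent The quasi-isometric rigidity theorem of Kleiner and Leeb \cite{KL97} also produces lattices in $\Aut(X)$. We can now identify them in every characteristic.

\begin{QICorollary}
  A finitely generated group which is quasi-isometric to $X$ is, modulo a finite normal subgroup, a uniform arithmetic lattice in $\Aut(X)$.
\end{QICorollary}

\begin{NoCorollary}
  Assume that $k$ has positive characteristic and that the absolute type of $\bG$ is not $A_n$. Then $\Aut(X)$ contains no uniform lattice, and $X$ is not quasi-isometric to any finitely generated group.
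\end{NoCorollary}

\noindent For example, the buildings of $\Sp_4$, $G_2$ and $E_8$ over $\laurent{\F_q}{t}$ are not the universal cover of any finite complex of finite groups. In characteristic zero, uniform lattices always exist \cite{BH78}. Finally, the main theorem extends to products.

\begin{ProductTheorem}
  Let $H$ be any totally disconnected, locally compact group. Then every lattice in $\Aut(X)\times H$ is virtually contained in $G\times H$.
\end{ProductTheorem}

\minisec{Details}
Every $g\in\Aut(X)$ determines a field automorphism $\sigma_g$. The main work is to find a single element $\gamma\neq1$ of the lattice with $\sigma_\gamma=1$. Margulis' method for the normal subgroup theorem then shows that the kernel of $\sigma$ has finite index. To find such an element, we let $\Aut(X)$ act semilinearly on a finite-dimensional $k$-vector space.

A uniform lattice has a periodic apartment. A translation $\gamma$ of this apartment contracts a subspace, which thereby becomes a finite-dimensional vector space over the field $\laurent{\F_p}{\gamma}$. The other translations are linear over this new field, so they satisfy linear relations. If $\sigma$ is injective, this contradicts the independence of field automorphisms.

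A non-uniform lattice is not known in advance to have a periodic apartment. We use its finite stabilisers instead, which grow exponentially along the cusps by property (T). If $\sigma$ is injective, they are Galois groups of extensions of local fields. Lagrange interpolation bounds their ramification, and the Hasse--Arf theorem then bounds their orders. This bound is subexponential, which is a contradiction.

\minisec{Previous results}
The closest earlier result is \cite[Theorem 1.2]{BCL19}: a Galois lattice in higher rank has no linear representation with infinite image. In other words, Theorem \ref{th:main} was known for linear lattices. Our proof does not use this. The same paper proves that uniform lattices in exotic $\tilde A_2$-buildings are not linear, which is one implication of Corollary \ref{cor:a2}. Which of the panel-regular lattices act on classical buildings has been studied by Witzel \cite{Wit17} and Radu \cite{Rad19}.

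L\'ecureux and Witzel prove the normal subgroup theorem for uniform lattices in all irreducible two-dimensional affine buildings. They conjecture that a non-arithmetic uniform lattice in an irreducible affine building of dimension at least two is virtually simple \cite[Conjecture B]{LW26}. The first examples confirming this are due to Titz Mite and Witzel \cite{TW25}. A uniform Galois lattice would have been a counterexample, since it has infinite image in a profinite group. Theorem \ref{th:main} settles the conjecture for Bruhat--Tits buildings, and hence in all dimensions greater than two. It says nothing about exotic buildings.

\section{Bruhat--Tits buildings and their automorphisms}\label{sec:buildings}

The group $\Aut(X)$ is locally compact and second countable, and its vertex stabilisers are compact and open. A subgroup is discrete if and only if its vertex stabilisers are finite. A lattice is uniform if and only if it has finitely many orbits of vertices.

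We write $d$ for the graph distance in the 1-skeleton of $X$ and $\theta$ for the maximal valency. If a group $F$ fixes a vertex $x$, then every vertex $y$ satisfies
\begin{equation}\label{eq:index}
  [F:F_y]\leq\theta^{d(x,y)}.
\end{equation}
As usual, $G^+$ is the subgroup of $G$ generated by the $k$-points of the unipotent radicals of parabolic $k$-subgroups.

\begin{Proposition}[\cite{Tit79} and Chapter I in \cite{Mar91}]\label{prop:basic}\leavevmode
  \begin{enumerate}
    \item The groups $G$ and $G^+$ are closed and cocompact in $\Aut(X)$. The group $G^+$ is simple, and it acts strongly transitively on $X$ and on the building at infinity.
    \item For every vertex $x$, the stabiliser $G_x$ is Zariski dense in $\bG$, and $x$ is the only point of $X$ fixed by $G^+_x$.
    \item The maximal flats of $X$ are the apartments of the maximal $k$-split tori $\bS$. The group $\bS(k)$ acts cocompactly by translations on its apartment, and $s\in\bS(k)$ acts non-trivially there if and only if $|\alpha(s)|\neq1$ for some root $\alpha$.
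  \end{enumerate}
\end{Proposition}

\noindent By the second statement, the centraliser of $G^+$ in $\Aut(X)$ is trivial. The full automorphism group has the following description, see also \cite[Section 9]{BCL19}.

\begin{Theorem}[Tits, 5.8--5.10 in \cite{Tit74}; Borel--Tits \cite{BT73}]\label{th:tits}
  The groups $G$ and $G^+$ are normal in $\Aut(X)$. For every $g\in\Aut(X)$ there is a unique $\sigma_g\in\Aut(k)$ such that conjugation by $g$ on $G$ is induced by a $\sigma_g$-semilinear automorphism of $\bG$. The map $\sigma\colon\Aut(X)\to\Aut(k)$ is a homomorphism whose kernel contains $G$ with finite index.
\end{Theorem}

\noindent We require two facts about unitary representations.

\begin{Theorem}[Kazhdan, Theorem 1.6.1 in \cite{BHV08}; Howe--Moore \cite{HM79}]\label{th:unitary}
  The group $G^+$ has property (T). In every ergodic probability measure preserving action of $G^+$, each element generating an unbounded subgroup is mixing.
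\end{Theorem}

\noindent By \cite[Theorem 1.7.1]{BHV08}, the group $\Aut(X)$ and all of its lattices have property (T) as well.

\begin{Definition}
  A lattice $\Gamma\leq\Aut(X)$ is \emph{arithmetic} if there are a global field $K$, a place $v$ with $K_v=k$ and a $K$-structure on $\bG$, anisotropic at all archimedean places, such that $\Gamma$ is commensurable with $\bG(K(v))$. Here $K(v)$ is the ring of elements of $K$ which are integral at all non-archimedean places other than $v$.
\end{Definition}

\begin{Theorem}[Margulis, Chapter IX in \cite{Mar91}; Venkataramana \cite{Ven88}]\label{th:margulis}
  Every lattice in $G$ is arithmetic.
\end{Theorem}

\noindent If $k$ has characteristic zero, then $\Aut(k)$ is finite and Theorem \ref{th:main} follows at once. In Sections \ref{sec:semilinear} to \ref{sec:nonuniform} we therefore assume that
\[
  k=\laurent{\F_q}{t},\qquad \cO=\F_q[[t]],\qquad |t|=q^{-1},
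\]
where $q$ is a power of the prime $p$.

\section{Semilinear maps over local fields}\label{sec:semilinear}

This section contains two restrictions on groups of semilinear maps which act faithfully on the field. The first one concerns centralisers, the second one finite groups.

Every automorphism of $k$ preserves the absolute value. For $n\geq1$ we set
\[
  \cN_n=\bigl\{\tau\in\Aut(k):\tau|_{\F_q}=\mathrm{id},\ \tau(t)\equiv t \bmod t^{n+1}\bigr\}.
\]
These are normal subgroups of finite index with trivial intersection, and $[\cN_n:\cN_{n+1}]=q$. We have
\begin{equation}\label{eq:depth}
  |\tau(a)-a|\leq q^{-n}|a|\qquad\text{for all }\tau\in\cN_n,\ a\in k.
\end{equation}

\begin{Definition}
  A \emph{normed space} is a finite-dimensional $k$-vector space $V$ with the maximum norm with respect to some basis $(e_j)$. For an additive map $f\colon V\to V$ we write $\|f\|=\sup_{v\neq0}\|fv\|/\|v\|$. An additive bijection $f$ is \emph{semilinear} if there is $\sigma_f\in\Aut(k)$ such that $f(av)=\sigma_f(a)f(v)$ for all $a\in k$ and $v\in V$. For a group $F$ acting by semilinear maps, we set
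  \[
    F(n)=\{f\in F:\sigma_f\in\cN_n\}.
  \]
\end{Definition}

\noindent A semilinear map satisfies $\|f\|=\max_j\|fe_j\|$. In particular, it is continuous.

\subsection{Centralisers of contractions}

Dedekind's lemma on the independence of field automorphisms remains true for convergent series. The proof is an instance of the non-archimedean Stone--Weierstrass theorem \cite{Kap50}.

\begin{Lemma}\label{lem:dedekind}
  Let $(\tau_i)_{i\in I}$ be a countable family of distinct automorphisms of $k$, and let $(a_i)_{i\in I}$ be a family in $k$ tending to zero. If $\sum_ia_i\tau_i(x)=0$ for all $x\in k$, then all $a_i$ vanish.
\end{Lemma}

\begin{proof}
  Let $\cF$ be the $k$-span of the functions $I\to k$, $i\mapsto\tau_i(x)$, where $x\in k$. This is a unital $k$-algebra of bounded functions, and $\sum_ia_if(i)=0$ for all $f\in\cF$.

  The polynomial $\delta(T)=(T^q-T)/t$ maps $\cO$ to $\cO$, and $|\delta(a)|=q|a|$ whenever $|a|<1$. Fix $i_0\in I$. For $j\neq i_0$, choose $x\in\cO$ with $\tau_{i_0}(x)\neq\tau_j(x)$, and write $|\tau_{i_0}(x)-\tau_j(x)|=q^{-m}$. Using the $m$-th iterate of $\delta$, we define
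  \[
    f_j(i)=\delta^{m}\bigl(\tau_i(x)-\tau_j(x)\bigr).
  \]
  The function $f_j$ lies in $\cF$, takes values in $\cO$ and satisfies $f_j(j)=0$ and $|f_j(i_0)|=1$.

  Assume that $a_{i_0}\neq0$. Let $f$ be the product of the $f_j$ over the finitely many $j\neq i_0$ with $|a_j|\geq|a_{i_0}|$. In the sum $\sum_ia_if(i)$, the term with index $i_0$ has strictly larger absolute value than every other term. So the sum is not zero, a contradiction.
\end{proof}

\noindent It is a familiar device in the theory of contraction groups to regard a contraction as the variable of a field of Laurent series, compare \cite{GW21}. We play this second vector space structure off against the first one.

\begin{Proposition}\label{prop:centraliser}
  Let a group $Z$ act by semilinear maps on a normed space $W\neq0$, and assume that $\sigma\colon Z\to\Aut(k)$ is injective. Let $\gamma$ be a central element of $Z$ such that $\gamma^nw\to0$ for all $w\in W$ as $n\to\infty$. Then $\langle\gamma\rangle$ has finite index in $Z$.
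\end{Proposition}

\begin{proof}
  We have $\|\gamma^n\|\to0$. Hence $W$ becomes a vector space over $E=\laurent{\F_p}{T}$ if we let $\sum_nc_nT^n$ act as $\sum_nc_n\gamma^n$.

  We claim that $e=\dim_EW$ is finite. Let $W_0$ be the unit ball and choose $m\geq1$ with $\|\gamma^m\|<1$. Then $\gamma^mW_0$ is an open subgroup of the compact group $W_0$, so it has a finite set $B$ of coset representatives. Every element of $W_0$ has an expansion $\sum_{i\geq0}\gamma^{mi}b_i$ with $b_i\in B$, and therefore lies in the $E$-span of $B$. Every element of $W$ is moved into $W_0$ by a power of $\gamma$. This proves the claim.

  The elements of $Z$ are additive, continuous and commute with $\gamma$, so they act $E$-linearly. Suppose that $z_0,\ldots,z_{e^2}$ lie in distinct cosets of $\langle\gamma\rangle$. They are linearly dependent in $\End_E(W)$. After clearing denominators we obtain a relation
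  \[
    \sum_{i=0}^{e^2}\sum_{n\geq0}c_{i,n}\,\gamma^nz_i=0
  \]
  with coefficients $c_{i,n}\in\F_p$, not all zero. Fix $w\in W\setminus\{0\}$ and a $k$-linear form $\lambda$ on $W$. Applying the relation to $xw$ gives
  \[
    \sum_{i,n}c_{i,n}\,\lambda(\gamma^nz_iw)\,\sigma_{\gamma^nz_i}(x)=0\qquad\text{for all }x\in k.
  \]
  The coefficients tend to zero. Since $\gamma$ has infinite order and $\sigma$ is injective, the automorphisms $\sigma_{\gamma^nz_i}$ are distinct. By Lemma \ref{lem:dedekind}, we have $c_{i,n}\lambda(\gamma^nz_iw)=0$ for all $i$ and $n$. As $\lambda$ was arbitrary, all $c_{i,n}$ vanish, a contradiction.
\end{proof}

\subsection{Finite groups}

The index of $\cN_n$ in $\cN_1$ is exponential in $n$. A finite subgroup meets far fewer cosets.

\begin{Lemma}\label{lem:hasse_arf}
  Let $F$ be a finite subgroup of $\cN_1$. Then $[F:F\cap\cN_n]\leq q^{\lceil\log_2n\rceil^2}$ for all $n\geq1$.
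\end{Lemma}

\begin{proof}
  The groups $F_i=F\cap\cN_i$ are the lower ramification groups of the totally ramified Galois extension $k/k^F$. Fix $r\geq1$. The quotient $Q=F_r/F_{2r}$ is abelian by \cite[IV, \S2, Proposition 10]{Ser79}. It is the Galois group of $k^{F_{2r}}/k^{F_r}$. By \cite[IV, \S1, Proposition 2 and Corollary to Proposition 3]{Ser79}, its lower ramification groups are $Q_i=Q$ for $i\leq r$ and $Q_i=F_i/F_{2r}$ for $r\leq i\leq2r$.

  Call $i$ a jump if $Q_i\neq Q_{i+1}$. All jumps lie between $r$ and $2r-1$. The Hasse--Arf theorem \cite[V, \S7]{Ser79} states that $\sum_{j=1}^i|Q_j|/|Q|$ is an integer for every jump $i$. If there is at most one jump, then $|Q|\leq q$. Otherwise let $i<i'$ be the last two jumps. Then $|Q_{i'}|\leq q$, and $(i'-i)|Q_{i'}|/|Q|$ is a positive integer. In both cases we obtain $[F_r:F_{2r}]\leq qr$.

  For $m=\lceil\log_2n\rceil$, this gives $[F:F_n]\leq\prod_{i=0}^{m-1}2^iq\leq q^{m^2}$.
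\end{proof}

\noindent The next lemma says that few vectors are almost invariant under many semilinear maps.

\begin{Lemma}\label{lem:interpolation}
  Let $n,R\geq1$ be integers and let $M$ be a normed space of dimension $D$ with unit ball $M_0$. Let $s_1,\ldots,s_R$ be semilinear maps of $M$ whose field automorphisms lie in distinct cosets of $\cN_n$ in $\cN_1$. Then the set
  \[
    Y=\{y\in M_0:\|s_iy-y\|\leq q^{-nR}\text{ for all }i\}
  \]
  has at most $q^D$ elements modulo $t^RM_0$.
\end{Lemma}

\begin{proof}
  Write $t_i=\sigma_{s_i}(t)$. Then $|t_i|=q^{-1}$, and $|t_i-t_j|\geq q^{-n}$ for $i\neq j$. The Lagrange coefficients
  \[
    \lambda_i=\prod_{j\neq i}\frac{t_j}{t_j-t_i}
  \]
  satisfy $|\lambda_i|\leq q^{(n-1)(R-1)}$, and $\sum_i\lambda_ir(t_i)=r(0)$ for every polynomial $r\in k[T]$ of degree less than $R$.

  Let $a\in\cO$. We regard it as a power series $a(T)\in\F_q[[T]]$, so that $\sigma_{s_i}(a)=a(t_i)$. Weierstrass division in $\cO[[T]]$ gives $a(T)=r(T)+u(T)\prod_i(T-t_i)$ with $\deg r<R$. Therefore
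  \[
    \sum_i\lambda_i\sigma_{s_i}(a)=r(0)\equiv a(0)\mod t^R\cO.
  \]
  Now consider the additive map $\Pi=\sum_i\lambda_is_i$. For $y\in Y$ we have
  \[
    \Pi(ay)=\sum_i\lambda_i\sigma_{s_i}(a)\,y+\sum_i\lambda_i\sigma_{s_i}(a)\,(s_iy-y)\equiv a(0)\,y\mod t^RM_0,
  \]
  because $nR-(n-1)(R-1)\geq R$. Let $M_1\subseteq M_0$ be the $\cO$-span of $Y$. The congruence shows that $\Pi$ induces a map
  \[
    M_1/tM_1\longrightarrow M_0/t^RM_0
  \]
  which sends the class of each $y\in Y$ to the class of $y$. Since $M_1$ is free of rank at most $D$, the domain has at most $q^D$ elements.
\end{proof}

\noindent We apply this to those elements of a finite group which are closest to being linear. The result is that most of the filtration $F(n)$ is concentrated in a short range of indices.

\begin{Proposition}\label{prop:gap}
  Let $V$ be a normed space, and set $D=(\dim V)^2$ and $b=(q^{D+1})!$. Let $F$ be a finite group of semilinear isometries of $V$ which $\sigma$ maps injectively into $\cN_1$. Let $R\geq1$ be an integer such that $\|f-1\|>q^{-R}$ for all $f\in F\setminus\{1\}$. Then, for every $n\geq1$,
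  \[
    |F(nR)|>q^D\qquad\text{implies}\qquad[F:F(n)]<bR.
  \]
\end{Proposition}

\begin{proof}
  Assume that $|F(nR)|>q^D$. Since $\sigma$ is injective, there is a largest $m$ with $|F(m)|>q^D$. We have $m\geq nR$ and $|F(m)|\leq q^{D+1}$. The centraliser $C$ of the normal subgroup $F(m)$ hence has index at most $b$ in $F$. Suppose that $[F:F(n)]\geq bR$. Then $[C:C(n)]\geq R$, and we choose $s_1,\ldots,s_R\in C$ in distinct cosets of $C(n)$.

  Let $M=\End_k(V)$ with the operator norm. This is a normed space of dimension $D$, and conjugation by $s_i$ is a $\sigma_{s_i}$-semilinear map of $M$. For $f\in F(m)$, let $\ell(f)\in M_0$ be the linear map which agrees with $f$ on the basis $(e_j)$. By \eqref{eq:depth}, we have
  \[
    \|f-\ell(f)\|\leq q^{-m}\leq q^{-nR}.
  \]
  As $s_i$ is an isometry commuting with $f$, it follows that $\|s_i\ell(f)s_i^{-1}-\ell(f)\|\leq q^{-nR}$. By Lemma \ref{lem:interpolation}, there are two distinct elements $f,f'\in F(m)$ with $\|\ell(f)-\ell(f')\|\leq q^{-R}$. But then $\|f^{-1}f'-1\|=\|f'-f\|\leq q^{-R}$, contrary to the choice of $R$.
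\end{proof}

\section{Uniform lattices}\label{sec:uniform}

We now connect the previous section with the building and show that $\sigma$ is not injective on a uniform lattice.

\begin{Construction}\label{con:rep}
  Let $\fg$ be the Lie algebra of $\bG$ over $k$. Since $\bG$ is adjoint, the adjoint representation is a closed embedding. Let $V\subseteq\End_k(\fg)$ be the $k$-span of $\Ad(G)$. By Theorem \ref{th:tits}, every $g\in\Aut(X)$ induces a $\sigma_g$-semilinear map of $\fg$. Conjugation by this map defines a semilinear action $\rho$ of $\Aut(X)$ on $V$, given by
  \[
    \rho(g)\sum_ia_i\Ad(g_i)=\sum_i\sigma_g(a_i)\Ad(gg_ig^{-1}).
  \]
  This action is faithful, because $G$ has trivial centraliser in $\Aut(X)$.

  For a vertex $x$, let $\Lambda_x$ be the $\cO$-span of $\Ad(G_x)$. This is a subring of $V$. It is bounded since $G_x$ is compact, and it spans $V$ since $G_x$ is Zariski dense. So it is the unit ball of a norm $\|\cdot\|_x$. We have $\rho(g)\Lambda_x=\Lambda_{gx}$, that is,
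  \[
    \|\rho(g)v\|_{gx}=\|v\|_x.
  \]
  In particular, the stabiliser of $x$ in $\Aut(X)$ acts by isometries of $\|\cdot\|_x$.
\end{Construction}

\noindent Translations of apartments have contracting directions in this representation.

\begin{Lemma}\label{lem:contraction}
  Let $g\in\Aut(X)$ act on an apartment $\Sigma$ as a non-trivial translation. Then there are a positive power $\gamma$ of $g$ and a vector $v\in V\setminus\{0\}$ with $\rho(\gamma)^nv\to0$.
\end{Lemma}

\begin{proof}
  Let $\bS$ be the split torus of $\Sigma$. By Proposition \ref{prop:basic}, the translations induced by $\bS(k)$ have finite index among all simplicial translations of $\Sigma$. So a positive power $\gamma$ of $g$ agrees on $\Sigma$ with some $s\in\bS(k)$. Choose a root $\alpha$ with $|\alpha(s)|<1$ and an element $u\neq1$ of its root group. Then $s^nus^{-n}\to1$.

  Set $v=\Ad(u)-1$ and let $x$ be a vertex of $\Sigma$. Since $\gamma^ns^{-n}$ fixes $x$, we obtain
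  \[
    \|\rho(\gamma^n)v\|_x=\|\rho(s^n)v\|_x=\|\Ad(s^nus^{-n})-1\|_x\longrightarrow0.\qedhere
  \]
\end{proof}

\noindent Such translations exist in every uniform lattice. For discrete groups, the following result goes back to Ballmann and Brin.

\begin{Theorem}[Caprace--Ciobotaru, Theorem 1.2 and Section 2.1 in \cite{CC15}]\label{th:regular}
  Every group acting cocompactly on $X$ by automorphisms contains a hyperbolic element whose set of minimal displacement in the CAT(0) metric is an apartment. The element acts on this apartment as a translation.
\end{Theorem}

\begin{Proposition}\label{prop:uniform}
  If $\Gamma\leq\Aut(X)$ is a uniform lattice, then $\sigma$ is not injective on $\Gamma$.
\end{Proposition}

\begin{proof}
  Let $g\in\Gamma$ be as in Theorem \ref{th:regular}, with apartment $\Sigma$ and translation length $l$. Its centraliser $Z$ in $\Gamma$ preserves $\Sigma$. By the usual argument of Selberg, $Z$ acts cocompactly on $\Sigma$. Indeed, consider the pairs $(x,g')$ consisting of a vertex $x$ and an element $g'\in\Gamma$ which moves $x$ by CAT(0) distance at most $l$. The group $\Gamma$ acts on these pairs by translation and conjugation, and there are finitely many orbits because $\Gamma$ is discrete and cocompact. Two pairs $(x,g)$ and $(x',g)$ in the same orbit differ by an element of $Z$. So $Z$ has finitely many orbits of vertices in $\Sigma$.

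  Let $\gamma$ be the power of $g$ from Lemma \ref{lem:contraction}. Then
  \[
    W=\{v\in V:\rho(\gamma)^nv\to0\}
  \]
  is non-zero. It is a $k$-subspace, since field automorphisms preserve the absolute value, and it is invariant under $Z$. If $\sigma$ were injective on $\Gamma$, then $\langle\gamma\rangle$ would have finite index in $Z$ by Proposition \ref{prop:centraliser}. A cyclic group of translations would then act cocompactly on $\Sigma$, which has dimension at least two. This is impossible.
\end{proof}

\section{Non-uniform lattices}\label{sec:nonuniform}

In this section we prove the same statement for non-uniform lattices. Let $\Gamma\leq\Aut(X)$ be a lattice and fix a vertex $o$. The \emph{height} of a vertex $x$ is
\[
  h(x)=d(x,\Gamma o).
\]
The vertices of bounded height form finitely many $\Gamma$-orbits, so $h$ is unbounded if $\Gamma$ is not uniform. We need two estimates in terms of the height. The first one expresses discreteness.

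\begin{Lemma}\label{lem:separation}
  There is an integer $c\geq1$ such that $\|\rho(\gamma)-1\|_x>q^{-c(1+h(x))}$ for all vertices $x$ and all $\gamma\in\Gamma\setminus\{1\}$.
\end{Lemma}

\begin{proof}
  Suppose that $\|\rho(\gamma)-1\|_o<1$. Then $\rho(\gamma)$ is an isometry of $\|\cdot\|_o$, so $\Lambda_{\gamma o}=\Lambda_o$. The group generated by $G_o$ and $G_{\gamma o}$ is therefore mapped by $\Ad$ into the ring $\Lambda_o$. Hence it is bounded and fixes a point of $X$. By Proposition \ref{prop:basic}, this forces $\gamma o=o$.

  Since $\Gamma_o$ is finite and $\rho$ is faithful, there is thus an integer $c_0\geq1$ with $\|\rho(\gamma)-1\|_o>q^{-c_0}$ for all $\gamma\neq1$. By conjugation, the same holds at every vertex of $\Gamma o$. As $G$ has finitely many orbits of edges, there is an integer $c_1\geq0$ such that the norms of adjacent vertices differ by a factor of at most $q^{c_1}$. The corresponding operator norms differ by a factor of at most $q^{2c_1}$. So $c=c_0+2c_1$ has the required property.
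\end{proof}

\noindent The second one is the well-known principle that a spectral gap makes cusps exponentially thin.

\begin{Lemma}\label{lem:growth}
  There is $\beta>0$ such that $|\Gamma_x|\geq e^{\beta h(x)}$ for all vertices $x$ of sufficiently large height.
\end{Lemma}

\begin{proof}
  Normalise the Haar measure such that the stabiliser $\Aut(X)_o$ has measure one, and let $\mu$ be the induced finite measure on $\Gamma\backslash\Aut(X)$. Set $E_j=\{\Gamma g:h(go)\geq j\}$. Then $\mu(E_j)\to0$.

  We apply property (T) to characteristic functions minus their mean values. This gives a compact set $Q\subseteq\Aut(X)$ and $\varepsilon>0$ such that every measurable set $E$ of at most half the total measure satisfies $\mu(Eg\setminus E)\geq\varepsilon\mu(E)$ for some $g\in Q$. Choose an integer $a\geq1$ with $d(o,go)\leq a$ for all $g\in Q$. Then $E_{j+a}\cup E_{j+a}g\subseteq E_j$ for all $g\in Q$, so
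  \[
    \mu(E_j)\geq(1+\varepsilon)\mu(E_{j+a})
  \]
  for large $j$. Hence $\mu(E_j)$ decays exponentially.

  For $x=go$, the image of $g\Aut(X)_o$ in $\Gamma\backslash\Aut(X)$ has measure $1/|\Gamma_x|$ and is contained in $E_{h(x)}$. This proves the lemma for vertices in the $\Aut(X)$-orbit of $o$. Every vertex is at uniformly bounded distance from this orbit, so the general case follows from \eqref{eq:index} after decreasing $\beta$.
\end{proof}

\noindent We now use Proposition \ref{prop:gap} to transport a bound on the ramification from the vertices of small height into the cusps. The exponential growth of the stabilisers allows us to do this in logarithmically many steps.

\begin{Proposition}\label{prop:nonuniform}
  If $\Gamma\leq\Aut(X)$ is a non-uniform lattice, then $\sigma$ is not injective on $\Gamma$.
\end{Proposition}

\begin{proof}
  Assume that $\sigma$ is injective on $\Gamma$. After passing to a subgroup of finite index, we have $\sigma(\Gamma)\subseteq\cN_1$. Let $c$ and $\beta$ be as in the previous two lemmas, and let $D$ and $b$ be the constants of Proposition \ref{prop:gap} for the space $V$. For a vertex $x$, we define
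  \[
    n(x)=\min\bigl\{n\geq1:|\Gamma_x(n)|\leq q^D\bigr\}.
  \]
  This number exists because $\sigma$ is injective. It depends only on the $\Gamma$-orbit of $x$, because the groups $\cN_n$ are normal.

  \emph{Step 1: Comparing two vertices.} Fix $0<\eta<1$ with $\theta^\eta\leq e^{\beta/2}$. Let $x$ be a vertex of large height $h=h(x)$, and set $R=c(1+h)$. Let $y$ be the vertex at distance $\lceil\eta h\rceil$ from $x$ on a shortest path to $\Gamma o$, so that $h(y)\leq(1-\eta)h$. We claim that
  \begin{equation}\label{eq:step}
    n(x)\leq R\,n(y).
  \end{equation}
  Write $n=n(y)$ and suppose that \eqref{eq:step} fails. Then $|\Gamma_x(nR)|>q^D$. By Lemma \ref{lem:separation}, we may apply Proposition \ref{prop:gap} to the action of $\Gamma_x$ on $(V,\|\cdot\|_x)$, and we obtain $[\Gamma_x:\Gamma_x(n)]<bR$. The stabiliser of $y$ in $\Gamma_x(n)$ is contained in $\Gamma_y(n)$. By \eqref{eq:index} and Lemma \ref{lem:growth}, we get
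  \[
    |\Gamma_y(n)|\geq\frac{|\Gamma_x|}{bR\,\theta^{\lceil\eta h\rceil}}\geq\frac{e^{\beta h/2}}{bc\,\theta\,(1+h)}.
  \]
  For large $h$, the right-hand side exceeds $q^D$. This contradicts the definition of $n(y)$ and proves \eqref{eq:step}.

  \emph{Step 2: Bounding the ramification.} For real $r\geq0$, let $\nu(r)$ be the maximum of $n(x)$ over the finitely many orbits of vertices of height at most $r$. By \eqref{eq:step}, we have
  \[
    \nu(r)\leq c(1+r)\,\nu\bigl((1-\eta)r\bigr)
  \]
  for all sufficiently large $r$. After $O(\log r)$ iterations the argument is bounded, and therefore $\log\nu(r)=O\bigl((\log r)^2\bigr)$.

  \emph{Step 3: Bounding the stabilisers.} Lemma \ref{lem:hasse_arf}, applied to $\sigma(\Gamma_x)$, gives
  \[
    |\Gamma_x|\leq q^D\,[\Gamma_x:\Gamma_x(n(x))]\leq q^{D+\lceil\log_2n(x)\rceil^2}.
  \]
  By Step 2, it follows that $\log|\Gamma_x|=O\bigl((\log h(x))^4\bigr)$ as $h(x)\to\infty$. Since the height is unbounded, this contradicts Lemma \ref{lem:growth}.
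\end{proof}

\section{Normal subgroups}\label{sec:normal}

Margulis' normal subgroup theorem \cite[Chapter IV]{Mar91} is stated for lattices in $G$, and the theorem of L\'ecureux and Witzel \cite{LW26} for uniform lattices in dimension two. We need the statement for all lattices in $\Aut(X)$, so we include a proof. The method is that of Margulis.

\paragraph{Situation} Let $\Gamma\leq\Aut(X)$ be a lattice and let $L$ be the closure of $\Gamma G^+$. Then $\Gamma$ is a lattice in $L$. Since $G^+$ is normal and $\Gamma G^+$ is dense, $G^+$ acts ergodically on $\Gamma\backslash L$.

Fix a maximal $k$-split torus $\bS$ and a minimal parabolic subgroup $P$ of $G$ containing $\bS(k)$. Let $\Omega=G/P$ be the space of chambers at infinity, with base point $\omega_0=P$. The group $L$ acts continuously on $\Omega$, and $G^+$ acts transitively. The stabiliser of $\omega_0$ in $L$ is an extension of the amenable group $P\cap G^+$ by the compact group $L/G^+$, so it is amenable. We endow $\Omega$ with a probability measure in the unique $G^+$-invariant measure class, which is also $L$-invariant.

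\begin{Proposition}\label{prop:ergodic}
  Every non-trivial normal subgroup $N$ of $\Gamma$ acts ergodically on $\Omega$.
\end{Proposition}

\begin{proof}
  Let $\varphi$ be the characteristic function of an $N$-invariant Borel set. For $g\in L$ we write $\varphi_g(\omega)=\varphi(g\omega)$.

  Fix a simple root $\alpha$. Let $P_\alpha\supset P$ be the corresponding parabolic subgroup of semisimple rank one. Let $M$ be its Levi subgroup containing $\bS(k)$, and let $U$ be the unipotent radical of the opposite parabolic subgroup. The set $\Omega_\alpha=P_\alpha\omega_0=M\omega_0$ is the residue of a panel. By the Bruhat decomposition, the map $(u,\omega)\mapsto u\omega$ identifies $U\times\Omega_\alpha$ with a conull open subset of $\Omega$, and it respects the natural measure classes.

  Since the rank is at least two, $U$ is not trivial. Choose $s\in\bS(k)\cap G^+$ which centralises $M$ and satisfies $s^nus^{-n}\to1$ for all $u\in U$. Then $s$ fixes $\Omega_\alpha$ pointwise and generates an unbounded subgroup.

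  \emph{Step 1: A limit function.} For $g\in L$, define $\psi_g$ by $\psi_g(u\omega)=\varphi(g\omega)$, where $u\in U$ and $\omega\in\Omega_\alpha$. We have
  \[
    \varphi_{gs^n}(u\omega)=\varphi\bigl(g\,(s^nus^{-n})\,\omega\bigr).
  \]
  For fixed $u$ and $\omega$, this function of $g$ converges to $\varphi(g\omega)$ in $L^1_{\mathrm{loc}}$, because right translation is continuous. By Fubini's theorem and dominated convergence, $\int_Q\|\varphi_{gs^n}-\psi_g\|_1\,dg\to0$ for every compact $Q\subseteq L$. So there is a sequence $n_j\to\infty$ such that $\varphi_{gs^{n_j}}\to\psi_g$ in $L^1(\Omega)$ for almost every $g$.

  \emph{Step 2: The limit is constant.} By Theorem \ref{th:unitary}, the element $s$ is mixing on $\Gamma\backslash L$. Hence a measurable set whose translates by $s^{n_j}$ miss a given non-empty open set for all large $j$ is a null set. It follows that, for almost every $g$, the sequence $\Gamma gs^{n_j}$ accumulates at every point of $\Gamma\backslash L$.

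  Fix $g$ with this property and with the property from Step 1. Let $l\in L$ and $\delta\in N$. Along a subsequence, we can write $gs^{n_j}=\gamma_jl_j$ with $\gamma_j\in\Gamma$ and $l_j\to l$. As $N$ is normal in $\Gamma$, the function $\varphi_{\gamma_jl_j}$ is invariant under $l_j^{-1}\delta l_j$. The action of $L$ on the measure algebra of $\Omega$ is jointly continuous, so $\psi_g$ is essentially invariant under $l^{-1}\delta l$.

  Thus $\psi_g$ is essentially invariant under the normal closure of $N$ in $L$. This normal closure contains $[N,G^+]$, which is equal to $G^+$ because $G^+$ is simple with trivial centraliser. Therefore $\psi_g$ is essentially constant. In other words, $\varphi_g$ is essentially constant on $\Omega_\alpha$ for almost every $g\in L$.

  \emph{Step 3: Varying the root.} By Fubini's theorem, there is $g_0\in L$ such that $\varphi_{g_0g}$ is essentially constant on $\Omega_\alpha$ for almost every $g\in G^+$ and every simple root $\alpha$. The element $g\mapsto\varphi(g_0g\omega_0)$ of $L^\infty(G^+)$ is hence right invariant under all groups $P_\alpha\cap G^+$. These groups generate $G^+$, so $\varphi$ is essentially constant.
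\end{proof}

\begin{Theorem}\label{th:nst}
  Every non-trivial normal subgroup $N$ of a lattice $\Gamma\leq\Aut(X)$ has finite index.
\end{Theorem}

\begin{proof}
  Let $\Gamma/N$ act on a non-empty compact metrisable space $Y$. Since $\Omega$ is the quotient of $L$ by an amenable subgroup, Furstenberg's lemma \cite[Proposition 4.3.9]{Zim84} provides a measurable $\Gamma$-equivariant map from $\Omega$ to the space of probability measures on $Y$. This map is $N$-invariant, so it is essentially constant by Proposition \ref{prop:ergodic}. Its value is an invariant probability measure. Hence $\Gamma/N$ is amenable. It also has property (T), so it is finite.
\end{proof}

\section{Arithmeticity}\label{sec:arithmeticity}

We can now prove the results of Section \ref{sec:results}. The field $k$ has arbitrary characteristic again.

\begin{Theorem}\label{th:main}
  Let $\Gamma$ be any lattice in $\Aut(X)$. Then $\Gamma\cap G$ has finite index in $\Gamma$, and $\Gamma$ is arithmetic.
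\end{Theorem}

\begin{proof}
  We claim that $\sigma(\Gamma)$ is finite. In characteristic zero, $\Aut(k)$ is finite. In positive characteristic, the kernel of $\sigma$ on $\Gamma$ is non-trivial by Propositions \ref{prop:uniform} and \ref{prop:nonuniform}, so it has finite index by Theorem \ref{th:nst}.

  By Theorem \ref{th:tits}, the group $\Gamma\cap G$ therefore has finite index in $\Gamma$. It is a lattice in $\Aut(X)$ and hence in the closed subgroup $G$. Now apply Theorem \ref{th:margulis}.
\end{proof}

\subsection{Lattices in affine buildings}

\begin{Corollary}\label{cor:dim3}
  Every lattice in the automorphism group of a locally finite, thick, irreducible affine building of dimension at least three is arithmetic.
\end{Corollary}

\begin{proof}
  Such a building is the Bruhat--Tits building of an absolutely simple group over a local field, see \cite{Tit86} and \cite[Chapter 28]{Wei09}. So Theorem \ref{th:main} applies.
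\end{proof}

\begin{Corollary}\label{cor:a2}
  For a uniform lattice $\Gamma$ in a locally finite, thick building of type $\tilde A_2$, the following are equivalent: the building is a Bruhat--Tits building; $\Gamma$ is arithmetic; $\Gamma$ is linear over a field.
\end{Corollary}

\begin{proof}
  The first condition implies the second by Theorem \ref{th:main}. An arithmetic lattice is virtually linear and hence linear. If the building is not a Bruhat--Tits building, then every linear representation of $\Gamma$ has finite image by \cite[Theorem 1.1]{BCL19}.
\end{proof}

\subsection{Quasi-isometries and compact quotients}

\begin{Corollary}\label{cor:qi}
  A finitely generated group which is quasi-isometric to $X$ is, modulo a finite normal subgroup, a uniform arithmetic lattice in $\Aut(X)$.
\end{Corollary}

\begin{proof}
  Left multiplication induces a proper and cobounded quasi-action of the group on $X$. By \cite[Theorem 1.1.3]{KL97}, every quasi-isometry of $X$ lies at bounded distance from a homothety, and the bound depends only on the quasi-isometry constants. Since $X$ is thick, a homothety of $X$ permutes the chambers, so it is an automorphism. This automorphism is unique, because $\Aut(X)$ acts faithfully at infinity. We obtain a proper and cocompact action by automorphisms. Its kernel is finite, and its image is arithmetic by Theorem \ref{th:main}.
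\end{proof}

\begin{Corollary}\label{cor:none}
  Assume that $k$ has positive characteristic and that the absolute type of $\bG$ is not $A_n$. Then $\Aut(X)$ contains no uniform lattice, and $X$ is not quasi-isometric to any finitely generated group.
\end{Corollary}

\begin{proof}
  By Theorem \ref{th:main}, a uniform lattice comes from a form of $\bG$ over a global function field $K$. This form is $K$-anisotropic by the compactness criterion \cite[I.3.2]{Mar91}. By a theorem of Harder \cite{Har75}, an anisotropic absolutely simple group over a global function field is of type $A_n$. The second statement follows from Corollary \ref{cor:qi}.
\end{proof}

\subsection{Products}

\begin{Theorem}\label{th:products}
  Let $H$ be any totally disconnected, locally compact group. Then every lattice in $\Aut(X)\times H$ is virtually contained in $G\times H$.
\end{Theorem}

\begin{proof}
  Let $\Gamma$ be such a lattice and let $\Gamma'$ be its projection to $\Aut(X)$. We have to show that $\sigma(\Gamma')$ is finite, so we may assume that $k$ has positive characteristic. Choose a compact open subgroup $H_0\leq H$. Then $\Gamma\cap(\Aut(X)\times H_0)$ projects onto a lattice $\Delta\leq\Aut(X)$, which is commensurated by $\Gamma'$. By Theorem \ref{th:main}, it is arithmetic with respect to a $K$-structure on $\bG$, where $K\subset k$ is a global field.

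  Let $C$ be the commensurator of $\Delta$ in $G$. Lattices in $G$ are Zariski dense \cite[II.4]{Mar91}. Conjugation by an element of $C$ hence maps a Zariski dense set of $K$-points to $K$-points, so it is defined over $K$. Since $\bG$ is adjoint, we obtain $C\subseteq\bG(K)$.

  Let $K_0\subseteq K$ be the field generated by the traces of $\Ad(C)$. The function $\tr\circ\Ad$ is not constant on $\bG$, as one sees on a maximal torus, and $C$ is Zariski dense. So $K_0$ is infinite. It is therefore a global function field, and $\Aut(K_0)$ is finite. The group $\Gamma'$ normalises $C$, and
  \[
    \tr\Ad(\gamma g\gamma^{-1})=\sigma_\gamma(\tr\Ad(g))\qquad\text{for }\gamma\in\Gamma',\ g\in C.
  \]
  Thus $\sigma(\Gamma')$ preserves $K_0$. Finally, $k$ is a finite extension of the closure of $K_0$, so only finitely many automorphisms of $k$ fix $K_0$ pointwise. Hence $\sigma(\Gamma')$ is finite.
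\end{proof}

\begin{Remark}
  Let $X_1,\ldots,X_m$ be irreducible Bruhat--Tits buildings of dimension at least two, with groups $G_1,\ldots,G_m$. Applying the theorem to each factor shows that every lattice in $\Aut(X_1)\times\cdots\times\Aut(X_m)$ is virtually contained in $G_1\times\cdots\times G_m$.
\end{Remark}

\section{Open problems}\label{sec:problems}

\minisec{Factors of rank one}
We have not considered irreducible lattices in $\Aut(G_1)\times\Aut(G_2)$, where $G_1$ and $G_2$ are groups of rank one. Section \ref{sec:semilinear} does not depend on the rank, but we used property (T) in Lemma \ref{lem:growth} and in Theorem \ref{th:nst}. Is every such lattice, in particular every non-uniform one, virtually contained in $G_1\times G_2$? One can also ask whether a Galois lattice of rank one can have a non-discrete commensurator in the group of semilinear automorphisms.

\minisec{Exotic buildings}
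The conjecture of L\'ecureux and Witzel is now a statement about exotic two-dimensional buildings only. By \cite{LW26}, it remains to show that their uniform lattices are never residually finite. Our method does not apply to them, since there is no field on which the lattice acts.

\begin{thebibliography}{BHV08}

\bibitem[BCL19]{BCL19} U.~Bader, P.-E.~Caprace and J.~L\'ecureux. On the linearity of lattices in affine buildings and ergodicity of the singular Cartan flow. \emph{J. Amer. Math. Soc.} 32 (2019), 491--562.

\bibitem[BH78]{BH78} A.~Borel and G.~Harder. Existence of discrete cocompact subgroups of reductive groups over local fields. \emph{J. Reine Angew. Math.} 298 (1978), 53--64.

\bibitem[BHV08]{BHV08} B.~Bekka, P.~de~la~Harpe and A.~Valette. \emph{Kazhdan's Property (T)}. Cambridge University Press, 2008.

\bibitem[BT73]{BT73} A.~Borel and J.~Tits. Homomorphismes ``abstraits'' de groupes alg\'ebriques simples. \emph{Ann. of Math.} 97 (1973), 499--571.

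\bibitem[Cam97]{Cam97} R.~Camina. Subgroups of the Nottingham group. \emph{J. Algebra} 196 (1997), 101--113.

\bibitem[CC15]{CC15} P.-E.~Caprace and C.~Ciobotaru. Gelfand pairs and strong transitivity for Euclidean buildings. \emph{Ergodic Theory Dynam. Systems} 35 (2015), 1056--1078.

\bibitem[Ess10]{Ess10} J.~Essert. \emph{Buildings, Group Homology and Lattices}. Dissertation, M\"unster, 2010. arXiv:1008.4908.

\bibitem[GW21]{GW21} H.~Gl\"ockner and G.~A.~Willis. Decompositions of locally compact contraction groups, series and extensions. \emph{J. Algebra} 570 (2021), 164--214.

\bibitem[Har75]{Har75} G.~Harder. \"Uber die Galoiskohomologie halbeinfacher algebraischer Gruppen III. \emph{J. Reine Angew. Math.} 274/275 (1975), 125--138.

\bibitem[HM79]{HM79} R.~Howe and C.~C.~Moore. Asymptotic properties of unitary representations. \emph{J. Funct. Anal.} 32 (1979), 72--96.

\bibitem[Kap50]{Kap50} I.~Kaplansky. The Weierstrass theorem in fields with valuations. \emph{Proc. Amer. Math. Soc.} 1 (1950), 356--357.

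\bibitem[KL97]{KL97} B.~Kleiner and B.~Leeb. Rigidity of quasi-isometries for symmetric spaces and Euclidean buildings. \emph{Publ. Math. IH\'ES} 86 (1997), 115--197.

\bibitem[LW26]{LW26} J.~L\'ecureux and S.~Witzel. The normal subgroup theorem for lattices on two-dimensional Euclidean buildings. Preprint, 2026. arXiv:2605.06163.

\bibitem[Mar91]{Mar91} G.~A.~Margulis. \emph{Discrete Subgroups of Semisimple Lie Groups}. Springer, 1991.

\bibitem[Rad19]{Rad19} N.~Radu. A homogeneous $\tilde A_2$-building with a non-discrete automorphism group is Bruhat--Tits. \emph{Geom. Dedicata} 199 (2019), 1--26.

\bibitem[Ser79]{Ser79} J.-P.~Serre. \emph{Local Fields}. Springer, 1979.

\bibitem[Tit74]{Tit74} J.~Tits. \emph{Buildings of Spherical Type and Finite BN-Pairs}. Lecture Notes in Mathematics 386, Springer, 1974.

\bibitem[Tit79]{Tit79} J.~Tits. Reductive groups over local fields. \emph{Proc. Sympos. Pure Math.} 33, Part 1 (1979), 29--69.

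\bibitem[Tit86]{Tit86} J.~Tits. Immeubles de type affine. In \emph{Buildings and the Geometry of Diagrams}, Lecture Notes in Mathematics 1181, Springer, 1986, 159--190.

\bibitem[TW25]{TW25} T.~Titz Mite and S.~Witzel. Non-residually finite $\tilde C_2$-lattices. Preprint, 2025. arXiv:2509.05054.

\bibitem[Ven88]{Ven88} T.~N.~Venkataramana. On superrigidity and arithmeticity of lattices in semisimple groups over local fields of arbitrary characteristic. \emph{Invent. Math.} 92 (1988), 255--306.

\bibitem[Wei09]{Wei09} R.~M.~Weiss. \emph{The Structure of Affine Buildings}. Princeton University Press, 2009.

\bibitem[Wit17]{Wit17} S.~Witzel. On panel-regular $\tilde A_2$ lattices. \emph{Geom. Dedicata} 191 (2017), 85--135.

\bibitem[Zim84]{Zim84} R.~J.~Zimmer. \emph{Ergodic Theory and Semisimple Groups}. Birkh\"auser, 1984.

\end{thebibliography}
\end{document}
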